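\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{known}[equation]{}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{para}[equation]{}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\Sg}{\mathbb S}
\newcommand{\NA}{\mathfrak B}
\newcommand{\hNA}{\widehat{\mathfrak B}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Cotor}{\operatorname{Cotor}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\rD}{\overline{\Delta}}
\newcommand{\pH}{{}^{p}\!H}

\begin{document}
\title{Connes' operator and the relations of Nichols algebras of Coxeter groups}
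\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Nichols algebra of the transpositions of $\Sg_n$ is not finitely presented for $n\geq7$. The same holds for every irreducible finite Coxeter group of rank at least $6$. For any Nichols algebra over a finite group, we show that Connes' operator identifies the second cohomology of the cobar construction with the space of minimal relations, and that the invariant relations form a Lie algebra. For Coxeter groups, this Lie algebra produces infinitely many relations from one relation of degree $14$.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a finite group and let $V$ be a finite-dimensional complex Yetter--Drinfeld module over $G$. Write $\NA=\NA(V)=T(V)/I$ for its Nichols algebra and
$$R_m(V):=I_m/(V\otimes I_{m-1}+I_{m-1}\otimes V)$$
for the space of its {\it minimal relations} of degree $m$. The algebra $\NA$ is finitely presented if and only if $R_m(V)=0$ for large $m$.

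A finite Coxeter group $W$ has a Yetter--Drinfeld module $V_W$ spanned by its roots, and $\NA_W:=\NA(V_W)$ is Bazlov's model for Schubert calculus~\cite{Ba}. For $W=\Sg_n$, the quadratic relations of $\NA_W$ define the Fomin--Kirillov algebra $\mathcal E_n$~\cite{FK}. A conjecture of Milinski and Schneider (\cite{MS}, see also~\cite{BLM}) predicted that $\mathcal E_n=\NA_{\Sg_n}$. This is true for $n\leq5$~\cite{MS,Gr}. For $n\geq 6$, both algebras have recently been proved infinite-dimensional~\cite{AAHLRV}, and Zhang~\cite{Zh} has disproved the conjecture by finding, with a computer, a primitive element of degree $14$ in $\mathcal E_6$. This leaves the question whether finitely many further relations suffice to present $\NA_{\Sg_n}$. Our first theorem answers it for all $n\geq7$.

\begin{theorem}\label{coxeter}
a) Let $W$ be an irreducible finite Coxeter group of rank at least $6$. Then $R_m(V_W)\neq0$ for every even $m\geq14$. In particular, $\NA_W$ is not finitely presented.

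b) For $n\geq7$, the kernel of $\mathcal E_n\to\NA_{\Sg_n}$ is not finitely generated as a two-sided ideal.
\end{theorem}

Our method does not decide the case of $\Sg_6$ (see Section~\ref{comparison}).

The proof starts from an idea of Menichi~\cite{Me}. On the cobar construction of a Hopf algebra, the cyclic operators of Connes and Moscovici~\cite{CM} are rotations compatible with operadic composition. As a result, Connes' operator $B$ controls the Gerstenhaber bracket, and a second bracket, of degree $-2$, appears. We use this idea for Nichols algebras in three steps:

-we define $B$ on $2$-cocycles so that its values are relations,

-we identify the antipode with a half-turn of the plane, and deduce from hard Lefschetz that $B$ is injective,

-we use the compatibility of $B$ with the Gerstenhaber bracket to show that the obstruction to a bracket of degree $-2$ on relations vanishes.

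Here is the outcome. We regard $\NA$ as a subalgebra of the quantum shuffle algebra $\Sh$, we write $\rD$ for the reduced coproduct, and we call an element {\it invariant} if it has trivial $G$-degree and is fixed by $G$.

\begin{theorem}\label{main}
Let $V$ be a finite-dimensional complex Yetter--Drinfeld module over a finite group.

a) For each $m\geq2$, Connes' operator (Definition~\ref{connes}) is an isomorphism of Yetter--Drinfeld modules
$$B:\Cotor^2_{\NA}(\C,\C)_m\longrightarrow R_m(V).$$

b) If $y\in\Sh_m$ is invariant and $\rD y\in\NA\otimes\NA$, then $[y,\NA]\subset\NA$. The commutator of such elements induces a Lie bracket on
$$\mathfrak n:=\bigoplus_{m\geq2}\Cotor^2_{\NA}(\C,\C)_m^{\inv}\cong\bigoplus_{m\geq2}R_m(V)^{\inv},$$
with $[\mathfrak n_m,\mathfrak n_{m'}]\subset\mathfrak n_{m+m'}$.
\end{theorem}

Part a) relies on the description of Nichols algebras by perverse sheaves due to Kapranov and Schechtman~\cite{KS}. The model for part b) is the Lie algebra of divided powers in a quantum group at a root of unity~\cite{Lu}, and its extension to finite-dimensional Nichols algebras of diagonal type~\cite{AAR}.

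Two further results lead from Theorem~\ref{main} to Theorem~\ref{coxeter}.

\begin{proposition}\label{raising}
Let $W$ be irreducible and simply laced, with Coxeter number $h\neq6$, and let $V=V_W$. Then $\mathfrak n_2$ is spanned by one element $\omega$, and $[\omega,-]:\mathfrak n_m\to\mathfrak n_{m+2}$ is injective for every $m>2$.
\end{proposition}

\begin{proposition}\label{seed}
The space $R_{14}(V_{\Sg_6})^{\inv}$ is nonzero.
\end{proposition}

The remaining sections are as follows.

{\bf 2) Nichols algebras.} We fix notation and state the results on perverse sheaves that we use.

{\bf 3) Connes' operator for a Nichols algebra.} We define $B$ and express it through the square of the antipode.

{\bf 4) Nichols algebras of Coxeter groups.} Assuming Theorem~\ref{main} and Proposition~\ref{seed}, we prove Proposition~\ref{raising} and Theorem~\ref{coxeter}.

{\bf 5) Proof of part a) of Theorem~\ref{main}.} We compute the rank of $B$ from the rotation of configurations of points in the plane.

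{\bf 6) Proof of part b) of Theorem~\ref{main}.} We apply $B$ to a Gerstenhaber bracket.

{\bf 7) Proof of Proposition~\ref{seed}.} We obtain the relation from degree $6$ covers of the line by curves of genus $2$.

{\bf 8) Comparison with Zhang.} We relate our results to~\cite{Zh} and say what remains open.

\section{Nichols algebras}
\begin{para}
A {\it Yetter--Drinfeld module} is a $G$-graded $G$-module $V$ such that $gV_k=V_{gkg^{-1}}$. These modules form a semisimple braided category, with $c(v\otimes w)=gw\otimes v$ for $v\in V_g$. If $v$ or $w$ is invariant, then $c(v\otimes w)=w\otimes v$. All our bialgebras are graded connected bialgebras in this category; see~\cite{AS}. We write $\mu$, $\Delta$ and $S$ for the product, the coproduct and the antipode.

The braiding of $V$ is unitary for a suitable Hermitian form. A braid acts on each summand $V_{g_1}\otimes\dots\otimes V_{g_m}$ by an element of $G^m$ followed by a permutation. Hence the braid group acts on $V^{\otimes m}$ through a finite group.
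\end{para}

\begin{para}
The bialgebra $\Sh=\bigoplus V^{\otimes m}$ has deconcatenation as coproduct and the quantum shuffle product $*$ as product. Its primitive elements are those of $V$. With $c_1=c\otimes1$ and $c_2=1\otimes c$, the product is
$$1+c,\qquad 1+c_2+c_1c_2,\qquad 1+c_1+c_2c_1$$
in bidegrees $(1,1)$, $(2,1)$ and $(1,2)$. The quantum symmetrizers $\mathfrak S_m$ form a bialgebra morphism $T(V)\to\Sh$, with kernel $I$ and image $\NA$. We have $R_m(V)=\Tor_2^{\NA}(\C,\C)_m$.
\end{para}

\begin{para}
The normalized cobar construction of $\NA$ begins with
$$\NA^+\xrightarrow{\ \rD\ }\NA^+\otimes\NA^+\xrightarrow{\ \rD\otimes1-1\otimes\rD\ }(\NA^+)^{\otimes3}.$$
Let $Z_m$ be the space of $2$-cocycles of degree $m\geq 2$. As $\Sh$ is cofree, each element of $Z_m$ equals $\rD y$ for a unique $y\in\Sh_m$. Thus
\begin{equation}\label{cotor}
\Cotor^2_{\NA}(\C,\C)_m=\{y\in\Sh_m:\rD y\in\NA\otimes\NA\}/\NA_m.
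\end{equation}
The graded dual of the coalgebra $\NA$ is the Nichols algebra of the transposed braiding, which is $\overline c^{\,-1}$ by unitarity. The symmetrizers of $c$ and $c^{-1}$ have the same kernel, since they differ by left multiplication by the half twist. Therefore
\begin{equation}\label{samedim}
\dim\Cotor^2_{\NA}(\C,\C)_m=\dim R_m(V).
\end{equation}
\end{para}

We use the standard formalism of perverse sheaves, including the equivariant one~\cite{BL}, and the decomposition and hard Lefschetz theorems in the following form.

\begin{known}\cite[6.2.5, 6.2.10]{BBD}\label{bbd}
Let $\pi:Y\to X$ be a projective morphism of complex varieties, $\eta$ a relatively ample class, and $P$ the intersection complex on $Y$ of a local system with finite monodromy. Put $K=R\pi_*P$. Then $K\cong\bigoplus_k\pH^k(K)[-k]$, each $\pH^k(K)$ is semisimple, and $\eta^k:\pH^{-k}(K)\to\pH^{k}(K)$ is an isomorphism for $k\geq0$.
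\end{known}

\section{Connes' operator for a Nichols algebra}\label{secconnes}
Fix $m\geq2$. Let $\hNA$ be the quotient of $T(V)$ by the ideal generated by the $I_j$ with $j<m$. This bialgebra agrees with $\NA$ in degrees less than $m$. Its primitive elements of degree $m$ form the space $\ker(\hNA_m\to\NA_m)=R_m(V)$.

In the cocyclic module of an ordinary Hopf algebra, the cyclic operator on $1$-cochains is $S$ and the extra degeneracy on $2$-cochains is $\mu(S\otimes1)$; see~\cite[Sections 5 and 6]{Me}. We keep the resulting formula for Connes' operator, but we evaluate it in $\hNA$:
$$\beta:=(1-S)\,\mu\,(S\otimes1):Z_m\longrightarrow\hNA_m.$$
Put $\theta:=c^2(S^2\otimes S^2)$ on $(\NA\otimes\NA)_m$. Both $\theta$ and the map $S^2$ on $\hNA_m$ are induced by the full twist of $V^{\otimes m}$. Choose $e\geq1$ such that the $e$-th power of the full twist is trivial on $V^{\otimes j}$ for all $j\leq m$.

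By an {\it $m$-extension} of $\NA$ we mean a graded object $A=A_0\oplus\dots\oplus A_m$, with a product and a coproduct satisfying the bialgebra axioms in total degree at most $m$, which agrees with $\NA$ in degrees less than $m$. Its antipode is defined recursively by $\mu(S\otimes1)\Delta=0$ in positive degrees. Multiplication gives a map $\iota:\hNA_m\to A_m$ compatible with $\rD$ and $S$.

\begin{lemma}\label{square}
a) If $A$ is an $m$-extension and $y\in A_m$, then $S^2y-y=\iota\beta(\rD y)$.

b) If $u\in Z_m$, then $\rD\beta(u)=\theta u-u$.
\end{lemma}
\begin{proof}
a) Let $a=\mu(S\otimes1)\rD y\in\hNA_m$. Then $Sy=-y-\iota a$, so $S^2y=y+\iota a-\iota Sa$.

b) Take $A_m=\{y\in\Sh_m:\rD y\in\NA\otimes\NA\}$ and choose $y\in A_m$ with $\rD y=u$. Apply $\rD$ to a), and use the identity $\Delta S^2=c^2(S^2\otimes S^2)\Delta$ of the Hopf algebra $\Sh$.
\end{proof}

By b), $\beta$ sends $\theta$-invariant cocycles into $R_m(V)$.

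\begin{definition}\label{connes}
{\it Connes' operator} is the map
$$B:Z_m\to R_m(V),\qquad B(u):=\frac1e\sum_{j=0}^{e-1}\beta(\theta^ju).$$
\end{definition}

It is a morphism of Yetter--Drinfeld modules and does not depend on $e$. In any $m$-extension, Lemma~\ref{square} gives $\rD S^2y=\theta\rD y$. By iteration,
\begin{equation}\label{power}
S^{2e}y-y=e\,\iota B(\rD y),\qquad y\in A_m.
\end{equation}
For $A=\hNA$ the left side vanishes. Hence $B$ kills coboundaries and is defined on $\Cotor^2_{\NA}(\C,\C)_m$.

\section{Nichols algebras of Coxeter groups}
The module $V_W$ is spanned by symbols $x_\alpha$ indexed by the roots, subject to $x_{-\alpha}=-x_\alpha$. The degree of $x_\alpha$ is the reflection $s_\alpha$, and $w\cdot x_\alpha=x_{w\alpha}$.

Until the end of the proof of Proposition~\ref{raising}, $W$ is irreducible and simply laced, so that $V=V_W$ is simple. Let $\sigma:V\otimes V\to\C$ be the scalar product for which the $x_\alpha$, $\alpha>0$, are orthonormal. It is a morphism of Yetter--Drinfeld modules. Moreover $\sigma c=-\sigma$, and the transpose of $c$ is $c^{-1}$. The invariants of $\Sh_2$ are spanned by
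$$\omega:=\sum_{\alpha>0}x_\alpha\otimes x_\alpha.$$
Since $\sigma$ vanishes on $\NA_2=\operatorname{im}(1+c)$ but not on $\omega$, we have $\mathfrak n_2=\C\omega$.

{\bf A computation in degree three.}
Put $\sigma_1=\sigma\otimes1$ and $\sigma_2=1\otimes\sigma$ on $V^{\otimes3}$. By naturality of the braiding,
\begin{equation}\label{natural}
\begin{gathered}
c_1c_2(\omega\otimes v)=v\otimes\omega,\qquad c_2c_1(v\otimes\omega)=\omega\otimes v,\\
\sigma_1c_2c_1=\sigma_2,\qquad \sigma_2c_1c_2=\sigma_1.
\end{gathered}
\end{equation}
For a root $\alpha$ there are $h-2$ unordered pairs of roots $\{\gamma,\gamma'\}$ with $\alpha+\gamma+\gamma'=0$. Write $a=x_\alpha$, $b=x_\gamma$, $b'=x_{\gamma'}$, and omit tensor signs. Summing over these pairs, define a morphism $p:V\to V^{\otimes3}$ by
$$p(a):=\frac12\sum(bb'b+b'bb').$$
Let $q:V^{\otimes3}\to V$ be its transpose.

\begin{lemma}\label{cubic}
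We have $q\,\mathfrak S_3=\sigma_1c_2-\sigma_2c_1$ and $q([\omega,v])=(2-h)v$ for $v\in V$.
\end{lemma}
\begin{proof}
By~(\ref{natural}), $[\omega,a]=c_2(\omega\otimes a)-c_1(a\otimes\omega)$. The terms of $\omega$ coming from $\pm\alpha$ or from roots orthogonal to $\alpha$ cancel. The reflection attached to any one of $a,b,b'$ sends that vector to its negative, and sends each of the other two to minus the remaining one. Hence
\begin{equation}\label{commutator}
[\omega,a]=\sum(b'ab+bab'-bb'b-b'bb').
\end{equation}
Pairing with $p(a)$ gives the second formula.

The transpose $\mathfrak S_3^t$ is the symmetrizer of $c^{-1}$. Its six terms give
$$\mathfrak S_3^t(bb'b)=bb'b-b'ab-bba+b'bb'+bba-bab',$$
which is symmetric in $b$ and $b'$. So $\mathfrak S_3^tp(a)=-[\omega,a]$. On the other hand, by~(\ref{natural}),
$$(\sigma_1c_2-\sigma_2c_1)^t(a)=c_2^{-1}(\omega\otimes a)-c_1^{-1}(a\otimes\omega)=-[\omega,a].$$
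Transposing proves the first formula.
\end{proof}

{\bf A lowering operator.}
Let $Q:=\sum1^{\otimes i}\otimes q\otimes1^{\otimes j}$. It is a coderivation of $\Sh$ of degree $-2$. Let $E$ be the coderivation which multiplies $\Sh_m$ by $m$. Put
$$\mathcal L:=\{y\in(\Sh^+)^{\inv}:\rD y\in\NA\otimes\NA\},$$
so that $\mathfrak n=\mathcal L/(\mathcal L\cap\NA)$ by~(\ref{cotor}). The subalgebra $\mathcal N\subset\Sh$ generated by $V$ and $\mathcal L$ is a sub-bialgebra, with $\mathcal N_2=\NA_2\oplus\C\omega$.

Let $\chi:\Sh\to\C$ be $\sigma/\sigma(\omega)$ in degree $2$ and zero in other degrees. It vanishes on products of elements of positive degree. Thus $(\chi\otimes1)\Delta$ and $(1\otimes\chi)\Delta$ are derivations. Both send $\omega$ to $1$, and both kill $V$ and $\mathcal L_m$ for $m>2$. They therefore restrict to the same derivation $\partial$ of $\mathcal N$, and
$$\Delta\partial=(\partial\otimes1)\Delta=(1\otimes\partial)\Delta.$$
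It follows that $\partial\otimes E$ and $E\otimes\partial$ are coderivations of the braided tensor product coalgebra $\mathcal N\otimes\mathcal N$. Finally, regard $\sigma$ as a linear form on $\mathcal N\otimes\mathcal N$ supported in bidegree $(1,1)$, and let
$$J:=(\sigma\otimes\mathrm{id}-\mathrm{id}\otimes\sigma)\Delta_{\mathcal N\otimes\mathcal N}$$
be the associated inner coderivation.

\begin{lemma}\label{leibniz}
There are scalars $\lambda,\lambda'$ with $\lambda-\lambda'=6-h$ such that, on $\mathcal N\otimes\mathcal N$,
$$Q\mu=\mu\,(Q\otimes1+1\otimes Q+J+\lambda\,\partial\otimes E+\lambda'E\otimes\partial).$$
\end{lemma}
\begin{proof}
The product $\mu$ is a coalgebra morphism. So, for any $\lambda$ and $\lambda'$, the difference $F$ of the two sides satisfies $\Delta F=(F\otimes\mu+\mu\otimes F)\Delta$. In the lowest degree where $F\neq0$, its values are primitive and hence lie in $V$. Since $F$ has degree $-2$, it is enough to make $F$ vanish in total degree $3$. It clearly vanishes in bidegrees $(3,0)$ and $(0,3)$.

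In bidegrees $(2,1)$ and $(1,2)$ the terms $Q\otimes1$ and $1\otimes Q$ are zero, and $\mu J$ is the restriction of $\sigma_1c_2-\sigma_2$ and of $\sigma_1-\sigma_2c_1$ respectively. By~(\ref{natural}) and Lemma~\ref{cubic},
$$(\sigma_1c_2-\sigma_2)(1+c_1)=(\sigma_1-\sigma_2c_1)(1+c_2)=\sigma_1c_2-\sigma_2c_1=q\,\mathfrak S_3.$$
Hence $F$ vanishes on $\NA_2\otimes V$ and on $V\otimes\NA_2$. Next, $\mu J(\omega\otimes v)=-2v$ and $\mu J(v\otimes\omega)=2v$. As $V$ is simple, we may define $\lambda$ and $\lambda'$ by
$$\lambda v=q(\omega*v)+2v,\qquad\lambda'v=q(v*\omega)-2v.$$
Then $F=0$, and $\lambda-\lambda'=(2-h)+4$ by Lemma~\ref{cubic}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{raising}]
The operator $J$ preserves $\NA\otimes\NA$ and $\partial$ kills $\NA$. By Lemma~\ref{leibniz} and induction on the degree, $Q(\NA)\subset\NA$. Being a coderivation, $Q$ then preserves $\mathcal L$ and acts on $\mathfrak n$.

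Let $y\in\mathcal L_m$ with $m>2$. We have $Q\omega=0$, $\partial\omega=1$ and $\partial y=0$. The elements $J(\omega\otimes y)$ and $J(y\otimes\omega)$ involve only the reduced coproducts of $\omega$ and $y$, so they lie in $\NA\otimes\NA$. Lemma~\ref{leibniz} therefore gives
\begin{equation}\label{sltwo}
Q[\omega,y]\equiv[\omega,Qy]+(6-h)\,m\,y\pmod{\NA}.
\end{equation}
By Theorem~\ref{main} b), $X:=[\omega,-]$ acts on $\mathfrak n$. Put $X':=Q/(6-h)$. Then
$$X'X=XX'+m\quad\text{on }\mathfrak n_m\text{ for }m>2,$$
and $X=0$ on $\mathfrak n_m$ for $m\leq2$. The nonzero eigenvalues of $XX'$ on $\mathfrak n_m$ are eigenvalues of $X'X$ on $\mathfrak n_{m-2}$. By induction, all eigenvalues of $X'X$ on $\mathfrak n_m$ are positive integers when $m>2$. So $X$ is injective there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{coxeter}]
To a word in the $x_\alpha$, attach the subgroup $H\subset W$ generated by the corresponding reflections. The braid group preserves $H$. Therefore $R_m(V_W)=\bigoplus_HR_{m,H}$, where $R_{m,H}$ depends only on the braided subspace $V_H$ spanned by the $x_\alpha$ with $s_\alpha\in H$.

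Suppose first that $W$ is simply laced. As its rank is at least $6$, we have $h>6$, and $W$ contains a parabolic subgroup $\Sg_6$. By Proposition~\ref{seed}, there is a nonzero $z\in R_{14}(V_{\Sg_6})^{\inv}$. Choose $H\subset\Sg_6$ such that the component $z_H$ is nonzero. It has trivial group degree and is fixed by $H$.

The group $H$ is a product of symmetric groups, and $\NA(V_H)$ is the tensor product of the Nichols algebras of the factors. Its minimal relations involving more than one factor are quadratic. So $H$ has only one nontrivial factor, and its root system is irreducible of type $A$. The normalizer $N$ of $H$ in $W$ acts on this root system by elements of $\pm H$. Since $14$ is even, $N$ fixes $z_H$. The terms of $\sum_{w\in W/N}w\cdot z_H$ lie in distinct summands, so this sum is a nonzero invariant relation. Thus $\mathfrak n_{14}\neq0$ by Theorem~\ref{main} a). By Proposition~\ref{raising}, $R_m(V_W)^{\inv}\cong\mathfrak n_m$ is nonzero for all even $m\geq14$.

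The only other groups of rank $r\geq6$ have type $B_r$. They contain a reflection subgroup of type $D_r$, whose minimal relations form a direct summand of those of $W$. This proves a). Part b) follows because $\mathcal E_n$ is finitely presented.
\end{proof}

\section{Proof of part a) of Theorem~\ref{main}}
By~(\ref{samedim}) and~(\ref{power}), it suffices to construct an $m$-extension $A$ such that $S^{2e}-1$ has rank $\dim R_m(V)$ on $A_m$. We use the correspondence of~\cite{KS} between perverse sheaves and bialgebras. We describe the direction that we need, in a form which displays the antipode.

{\bf Configurations of points.}
Stratify $X_k:=\Sym^k\C$ by the multiplicities of the points. Let $L_k$ be the local system on the open stratum with fibre $V^{\otimes k}$ on which the elementary braids act by $-c$. For $k<m$, let $P_k:=\IC(L_k)$. Let $P_m$ be any perverse sheaf, constructible for this stratification, which agrees with $\IC(L_m)$ outside the small diagonal. The sheaves carry a $G$-grading and a compatible $G$-action, and the constructions below respect them.

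For $t\in\R$ and $i,j\geq1$, consider the pairs $(D,D')\in X_i\times X_j$ such that
$$\operatorname{Re}\big(\exp(-t\sqrt{-1})\,(z'-z)\big)>0\quad\text{for all }z\in D,\ z'\in D'.$$
They form an open subset of $X_{i+j}$ on which $P_{i+j}\cong P_i\boxtimes P_j$. We take the tautological isomorphism for $t=0$ and continue it in $t$.

For a locally closed subset $Y\subset\C$, let $F_k(Y)$ be the cohomology complex of the $!$-restriction of $P_k$ to $\Sym^kY$. Put $F(Y):=\bigoplus_{k\leq m}F_k(Y)$. It is covariant for closed inclusions and contravariant for open inclusions. Isotopies of the plane preserve the strata, so they transport $F$. If $Y$ and $Y'$ are separated in the direction $t$ as above, then
\begin{equation}\label{kunneth}
F(Y\sqcup Y')=F(Y)\otimes F(Y')\quad\text{in total degree at most }m.
\end{equation}

Call $Y$ {\it negligible} if it is a product of two real intervals, one of which contains exactly one of its two ends. Then $F_k(Y)=0$ for $k\geq1$. Indeed, let $Y=[a,b)\times J$ with $b\leq\infty$, and let $J'$ be an open interval in which $J$ is closed. A flow on $(-\infty,b)$ conjugate to the translations identifies $\Sym^k((-\infty,b)\times J')$, as a stratified space, with a product $(-\infty,b)\times Z$. The first coordinate is the least real part, and $\Sym^kY$ becomes $[a,b)\times Z'$. The claim follows because the constant sheaf on $(-\infty,b)$ has no cohomology with supports in $[a,b)$.

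Suppose now that a set is cut into pieces by horizontal lines, or by vertical lines. Filtering by the number of points in a piece and using~(\ref{kunneth}), we obtain the following {\it excision rule}: removing a negligible piece, open or closed, does not change $F$.

{\bf The bialgebra.}
Put $A:=F(\R)$. Stretching the imaginary parts shows that the inclusion
$$\{\operatorname{Re}\textstyle\sum z_i^2<0\}\subset X_k\setminus\Sym^k\R$$
is a stratified homotopy equivalence. So $A_k$ is the complex of vanishing cycles of $P_k$ for the function $\sum z_i^2$, whose only stratified critical point is the origin. Hence $A_k$ is a vector space in cohomological degree $0$, and it is an exact functor of $P_k$. We have $A_1=V$.

By translation and excision, $F$ of a horizontal open interval or of a horizontal closed strip is identified with $A$. Let $\Sigma=\R\times[0,1]$, with lower edge $\ell_0$ and upper edge $\ell_1$. Define
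$$\mu:A\otimes A=F(\ell_0\sqcup\ell_1)\to F(\Sigma)=A,\qquad
\Delta:A=F(\R)\to F(\R\setminus[0,1])=A\otimes A,$$
using $t=\pi/2$ for $\mu$ and $t=0$ for $\Delta$. Three lines give associativity and three intervals give coassociativity. Cutting $\Sigma$ vertically cuts $\ell_0\sqcup\ell_1$ into four half-lines. Their identifications with $A^{\otimes4}$, by rows and by columns, differ by a half-turn exchanging the two middle factors. With the appropriate orientation of elementary braids, this exchange is $c$: the sign in $-c$ cancels the Koszul sign of the perverse shifts. This is the bialgebra axiom.

Filter $X_k$ by the number of distinct imaginary parts. The piece where they have multiplicities $k_1,\dots,k_j$ contributes $A_{k_1}\otimes\dots\otimes A_{k_j}$ in degree $-j$, and the boundary maps merge adjacent lines. This is the bar complex of $A$, so
$$H^{-j}(X_k,P_k)=\Tor^A_j(\C,\C)_k.$$
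By scaling, the left side is also the stalk cohomology at the origin.

Suppose that $P_k=\IC(L_k)$ and $k\geq2$. Then $H^{-1}(X_k,P_k)=0$ by the support condition along the small diagonal, so $A_k$ is spanned by products. Also $P_k$ is a perverse subsheaf of the derived direct image of $L_k[k]$. By exactness, the iterated coproduct $A_k\to V^{\otimes k}$ is injective. These two properties characterize the Nichols algebra. Hence $A$ is an $m$-extension of $\NA$, and $A_m=\NA_m$ if $P_m=\IC(L_m)$.

Write $X_m=\C\times X$, where $X$ is the space of configurations with sum zero. Let $\mathcal P$ be the intersection complex of $L_m$ on $X$, and let $i:\{0\}\to X$ be the inclusion. Taking $j=2$, we recover the case of~\cite[Corollary 3.3.5]{KS} that we need:
\begin{equation}\label{stalk}
R_m(V)\cong H^{-1}(i^*\mathcal P)\quad\text{as Yetter--Drinfeld modules}.
\end{equation}

{\bf The antipode.}
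The next lemma makes precise a picture familiar in topological field theory.

\begin{lemma}\label{halfturn}
The map $\rho:A\to A$ given by rotating the plane counterclockwise through the angle $\pi$ is the antipode.
\end{lemma}
\begin{proof}
Consider the sets
$$Y:=\Sigma\setminus\big((0,\infty)\times(0,1)\big),\qquad
\Gamma:=\big([0,\infty)\times\{0,1\}\big)\cup\big(\{0\}\times[0,1]\big).$$
The map $F(\Gamma)\to F(Y)\to F(\Sigma)$ vanishes in positive degrees, because it factors through $F$ of the negligible set $[0,\infty)\times[0,1]$. By excision, $F(\ell_0\sqcup\ell_1)\to F(Y)$ is an isomorphism, and it identifies $F(Y)\to F(\Sigma)$ with $\mu$.

The sets $\Gamma$, $Y$ and $\ell_0\sqcup\ell_1$ meet the half-plane $\operatorname{Re}z>0$ in the same two half-lines. So $F(\Gamma)\to F(Y)=A\otimes A$ is the restriction to these half-lines.

Now move $\R$ onto $\Gamma$ by an isotopy. First translate $(1,\infty)$ onto $(0,\infty)\times\{1\}$, keeping $(-\infty,0)$ fixed. The separating direction can then be turned from $t=0$ to $t=\pi/2$. Next rotate $(-\infty,0)$ through the lower half-plane onto $(0,\infty)$. This identifies the restriction map with $(\rho\otimes1)\Delta$. Therefore $\mu(\rho\otimes1)\Delta=0$ in positive degrees.
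\end{proof}

\begin{proof}[Proof of part a) of Theorem~\ref{main}]
Let $\TT=\C^*$ act on $X$ by scaling the points through its $e$-th power. Then $\mathcal P$ is equivariant. Let $\delta$ be the skyscraper sheaf at $0$ and put $R:=H^{-1}(i^*\mathcal P)$. The truncation morphism $\mathcal P\to R\otimes\delta[1]$ defines an extension of equivariant perverse sheaves
$$0\to R\otimes\delta\to\mathcal Q\to\mathcal P\to0,$$
and $i^*\mathcal Q$ lies in degrees at most $-2$. We claim that
\begin{equation}\label{noext}
\operatorname{Ext}^1_{\TT}(\delta,\mathcal Q)=H^1_{\TT}(i^!\mathcal Q)=0.
\end{equation}
The calculation is the usual one for a cone; compare~\cite{BL}. Put $N^j:=H^j_{\TT}(i^*\mathcal Q)$ and $M^j:=H^j_{\TT}(X\setminus0,\mathcal P)$. There is an exact sequence
$$\cdots\to H^j_{\TT}(i^!\mathcal Q)\to N^j\to M^j\to H^{j+1}_{\TT}(i^!\mathcal Q)\to\cdots$$
of modules over $H^*_{\TT}(\mathrm{pt})=\C[\xi]$. As $i^!\mathcal Q$ lies in nonnegative degrees, $N^j\cong M^j$ for $j\leq-2$. As $i^*\mathcal Q$ lies in degrees at most $-2$, the Gysin sequence gives $N^1=\xi^2N^{-3}$.

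The module $M$ is the intersection cohomology of the weighted projective space $(X\setminus0)/\TT$, with coefficients in the part of $L_m$ fixed by the generic stabilizer. It is centred in degree $-1$, and $\xi$ acts as a nonzero multiple of an ample class. By~\ref{bbd}, the maps $\xi:M^{-2}\to M^0$ and $\xi^2:M^{-3}\to M^1$ are bijective. Hence $N^0\to M^0$ is surjective and $N^1\to M^1$ is injective. This proves~(\ref{noext}).

Now forget equivariance and let $C:=\operatorname{Ext}^1(\delta,\mathcal Q)=H^1(i^!\mathcal P)$. The Verdier dual of $\mathcal P$ is its complex conjugate, so $\dim C=\dim R$. Form the universal extension
$$0\to\mathcal Q\to\Xi\to C\otimes\delta\to0.$$
Let $\tau$ be the automorphism of $\Xi$ given by $e$ full turns of the plane. It is the identity on $\mathcal Q$ and on $C\otimes\delta$, so $\tau-1$ comes from a morphism $C\otimes\delta\to\mathcal Q$. This morphism is injective. Otherwise some nonsplit extension of $\delta$ by $\mathcal Q$ would have trivial monodromy along $\TT$. It would then be equivariant, contrary to~(\ref{noext}).

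Take for $P_m$ the shifted pullback of $\Xi$ to $X_m=\C\times X$. The exact functor $F_m(\R)$ sends the shifted pullback of $\delta$ to a line. By Lemma~\ref{halfturn}, it sends $\tau$ to $S^{2e}$. So $S^{2e}-1$ has rank $\dim C$ on $A_m$, and this equals $\dim R_m(V)$ by~(\ref{stalk}).
\end{proof}

\section{Proof of part b) of Theorem~\ref{main}}
In a Batalin--Vilkovisky algebra, $B$ is a derivation of the Gerstenhaber bracket. We need a braided form of this fact for the bracket of a $2$-cocycle with an element of $V$, and we prove it directly.

Let $m\geq3$, and let $y\in\Sh_{m-1}$ be invariant with $u:=\rD y\in\NA\otimes\NA$. For $v\in V$, invariance of $y$ gives
$$\rD[y,v]=[u,\,v\otimes1+1\otimes v]=:\{u,v\}\in Z_m.$$

\begin{lemma}\label{bracket}
We have $B\{u,v\}=0$.
\end{lemma}
\begin{proof}
Let $\hNA$ and $e$ be as in Section~\ref{secconnes}, for the degree $m$. Adjoin freely to $\hNA$ an invariant generator $\tilde y$ of degree $m-1$, with $\rD\tilde y=u$. As $u$ is an invariant cocycle, this gives a graded connected bialgebra containing $\hNA$.

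Its truncation in degree $m-1$ is an $(m-1)$-extension of $\NA$ in which the relations $R_{m-1}(V)$ hold. So~(\ref{power}) gives $S^{2e}\tilde y=\tilde y$. The braiding with an invariant element is the flip, and $Sv=-v$. Hence
$$S^{2e}[\tilde y,v]=[S^{2e}\tilde y,v]=[\tilde y,v].$$
The subalgebra generated by $V$ and $[\tilde y,V]$ gives an $m$-extension for which $\iota$ is injective, and $\rD[\tilde y,v]=\{u,v\}$. A second application of~(\ref{power}) proves the lemma.
\end{proof}

\begin{proof}[Proof of part b) of Theorem~\ref{main}]
By Lemma~\ref{bracket} and part a), $\{u,v\}$ is a coboundary in the cobar construction of $\NA$. By~(\ref{cotor}), $[y,v]\in\NA$. Since $V$ generates $\NA$, the derivation $f:=[y,-]$ preserves $\NA$.

Let $y'$ be a second such element, with $u'=\rD y'$ and $f'=[y',-]$. Then
$$\rD[y,y']=(f\otimes1+1\otimes f)u'-(f'\otimes1+1\otimes f')u+[u,u']\in\NA\otimes\NA.$$
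So these elements form a Lie subalgebra of $\Sh$, and those lying in $\NA$ form an ideal of it. By~(\ref{cotor}), the quotient is $\mathfrak n$.
\end{proof}

\section{Proof of Proposition~\ref{seed}}
{\bf Reduction to a Hurwitz space.}
Let $V^-$ have a basis $x_t$ indexed by the transpositions of $\Sg_6$, with $x_t$ of degree $t$ and $g\cdot x_t=\operatorname{sgn}(g)x_{gtg^{-1}}$. Vendramin~\cite{Ve} proved that $V^-$ is the twist of $V_{\Sg_6}$ by a $2$-cocycle of the group $\Sg_6$. Such a twist is a braided autoequivalence of the Yetter--Drinfeld category, so it preserves the dimension of $R_{14}^{\inv}$. We may thus work with $V^-$.

For $V^-$, the operators $-c$ are the Hurwitz moves on tuples of transpositions; see~\cite{ETW,Ch}. Let $X\cong\C^{13}$ be the space of divisors of degree $14$ on $\C$ with sum zero. Let $\mathcal H$ parametrize connected degree $6$ covers $f:C\to\PP^1$ which are simply branched along a reduced divisor in $X$ and unramified elsewhere. These curves have genus $2$. The space $\mathcal H$ is a finite covering of the open stratum of $X$. The direct image $L$ of its constant sheaf is a direct summand of $L_{14}^{\inv}$. By~(\ref{stalk}), we must show that
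\begin{equation}\label{goal}
H^{-1}(\IC(L)_0)\neq0.
\end{equation}

{\bf A proper model.}
Number the poles $p_1,\dots,p_6$ of $f$ and let $D$ be their sum. A function in $H^0(C,2D)$ has an expansion $a_if^2+b_if+O(1)$ at $p_i$. The resulting vectors $(a,b)$ form a subspace $\Lambda(C,f)\subset\C^{12}$ of dimension $10$. Let $\overline{\mathcal H}$ be the normalization of $X$ in $\mathcal H$, and let
$$Y\subset\overline{\mathcal H}\times\big(\mathrm{Gr}(10,12)/\Sg_6\big)$$
be the closure of the graph of $\Lambda$. The morphism $\pi:Y\to X$ is projective, and $Y$ equals $\mathcal H$ over the open stratum.

We bound the fibres of $\pi$ by counting singular curves with a given normalization, as is done in~\cite{De,BGS,Ch}.

\begin{lemma}\label{fibres}
a) Over a stratum of $X$ of codimension $k>0$, the fibres of $\pi$ have dimension less than $k/2$.

b) The fibre $Y_0=\pi^{-1}(0)$ has dimension $6$.
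\end{lemma}
\begin{proof}
a) A point of $Y$ is the limit of a family of covers over a punctured disc. After a base change, the poles are numbered. Extend the family over the disc by normalization. A normal surface is Cohen--Macaulay, so the special fibre $C_0$ is finite and flat over $\PP^1$. It is \'etale outside the limiting branch divisor, which is its discriminant. Thus $C_0$ is reduced and connected, of arithmetic genus $2$, and
$$f_*\mathcal O_{C_0}=\mathcal O\oplus\bigoplus_{i=1}^5\mathcal O(-e_i),\qquad e_i\geq1,\quad\sum e_i=7.$$
Since $e_i\leq3$, we have $H^1(C_0,2D)=0$. So $\Lambda(C_0,f)$ has dimension $10$ and is the limit of the subspaces $\Lambda$. It is therefore enough to bound the number of parameters of the covers $C_0$ with a given discriminant.

There are finitely many choices for the normalization of $C_0$ and for the points to be identified. Consider a singular point with $r$ branches. On the normalization, a local coordinate $x$ of $\PP^1$ is $(t_1^{\nu_1},\dots,t_r^{\nu_r})$, where $r\leq n:=\sum\nu_i\leq6$. Let $\mathfrak r$ be the radical of $\prod\C[[t_i]]$. The completed local ring is $\C\oplus\mathfrak m$, where $\mathfrak m$ is a subalgebra of $\mathfrak r$ containing $x$ and a power of $\mathfrak r$. Its codimension $g$ in $\mathfrak r$ is the genus of the singularity, so $g\leq2$. The point contributes
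$$w=2(g+r-1)+n-r=2g+n+r-2$$
to the discriminant. We claim that $\mathfrak m$ depends on $d$ parameters, where
\begin{equation}\label{localbound}
2d\leq w-2=2g+n+r-4.
\end{equation}
If $g=0$, then $d=0$ and $r\geq2$, so this holds. Assume $g\geq1$.

Suppose that $\mathfrak m\supset\mathfrak r^2$. Then $\mathfrak m$ is given by a subspace of codimension $g$ of $\mathfrak r/\mathfrak r^2=\C^r$ containing the class of $x$. If some $\nu_i=1$, then $d\leq g(r-1-g)$. This gives~(\ref{localbound}) at once for $g=1$, and for $g=2$ because $3r\leq n+12$. If all $\nu_i\geq2$, then $d\leq g(r-g)$, and~(\ref{localbound}) follows from $2r\leq n\leq6$.

Suppose that $\mathfrak m\not\supset\mathfrak r^2$. A subalgebra of a nilpotent algebra which spans it modulo its square is the whole algebra. Hence $g=2$, the algebra $\mathfrak m':=\mathfrak m+\mathfrak r^2$ is given by a hyperplane $\ell=0$ of $\C^r$, and $\mathfrak m$ is given by a hyperplane of $\mathfrak m'/\mathfrak m'^2$. If $\ell$ involves at least two coordinates, then $\mathfrak m'^2\supset\mathfrak r^3$, and $\mathfrak r^2/\mathfrak m'^2$ is dual to the space of diagonal quadratic forms divisible by $\ell$. Such a form has rank at most $2$. There are three cases:

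-if $\ell$ involves three or more coordinates, then $\mathfrak m'^2=\mathfrak r^2$, which is excluded,

-if $\ell$ involves two, it depends on one parameter and $\dim\mathfrak m'/\mathfrak m'^2=r$,

-if $\ell$ involves one, there are finitely many choices and $\dim\mathfrak m'/\mathfrak m'^2=r+1$.

\noindent So $d\leq r$, and~(\ref{localbound}) holds again.

Let the discriminant have multiplicities $m_j$. Summing~(\ref{localbound}) over the singular points, we find that twice the dimension of the fibre is at most $\sum_{m_j\geq2}(m_j-2)$. This is less than $\sum(m_j-1)=k$.

b) By a), $\dim Y_0\leq6$. For a cover in $\mathcal H$, put $U:=\{b:(0,b)\in\Lambda(C,f)\}$. This is the annihilator of the plane
$$\Pi=\{(\operatorname{Res}_{p_i}f\varphi)_i:\varphi\in H^0(C,\Omega^1)\},$$
which lies in the hyperplane of $\C^6$ of vectors with sum zero. As $s\to0$, the branch divisor of $sf$ tends to $0$ and $\Lambda(C,sf)$ tends to $\C^6\oplus U$. It remains to see that the planes $\Pi$ are dense in $\mathrm{Gr}(2,5)$, which has dimension $6$.

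A general plane is spanned by vectors $(r_i)$ and $(r_it_i)$ with sum zero, where the $r_i$ are nonzero and the $t_i$ are distinct. Choose a genus $2$ curve $v^2=\phi(t)$ with $\phi(t_i)\neq0$, and a point $p_i$ above each $t_i$. Its holomorphic forms are spanned by $dt/v$ and $t\,dt/v$. By the Mittag-Leffler criterion, there is a function $f$ whose only poles are simple poles at the $p_i$, with $\operatorname{Res}_{p_i}f\,dt/v=r_i$. This cover has the prescribed plane $\Pi$. A small deformation of it, followed by a translation, belongs to $\mathcal H$.
\end{proof}

Since $Y$ may be singular, Lemma~\ref{fibres} does not identify $\IC(L)$ with $R\pi_*\IC_Y$. We use relative hard Lefschetz to deal with the other summands.

\begin{proof}[Proof of Proposition~\ref{seed}]
Put $K:=R\pi_*\IC_Y$ and $K':=R\pi_*\C_Y[13]$, and let $K'\to K$ be the natural morphism. Let $\eta$ be a relatively ample class. Denote by $\zeta\in H^{-1}(K_0)$ the image of $\eta^6\in H^{12}(Y_0)=H^{-1}(K'_0)$.

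We have $\eta\zeta=0$, since $\dim Y_0=6$. We also have $\zeta\neq0$. Indeed, let $\widetilde Y\to Y$ be a projective resolution, with fibre $\widetilde Y_0$ over $0$. By~\ref{bbd}, the pullback $H^{12}(Y_0)\to H^{12}(\widetilde Y_0)$ factors through $H^{-1}(K_0)$. The pullback of $\eta^6$ has positive degree on a $6$-dimensional subvariety of $\widetilde Y_0$ which is generically finite over its image in $Y_0$.

Choose a decomposition $K\cong\bigoplus\pH^k(K)[-k]$. Its summands are $\IC(L)$ and shifts of perverse sheaves supported on the discriminant hypersurface. By Lemma~\ref{fibres} a), $K'$ lies in perverse degrees at most $0$, and its restriction to that hypersurface lies in perverse degrees at most $-1$. So $K'$ maps by zero to the summands with $k>0$, and to the summands with $k=0$ supported on the hypersurface. The summands with $k\leq-2$ have no stalk cohomology in degree $-1$. Therefore
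$$\zeta=\zeta'+\zeta'',\qquad\zeta'\in H^{-1}(\IC(L)_0),\quad\zeta''\in H^0(\pH^{-1}(K)_0).$$
Suppose that $\zeta'=0$. Then the component of $\eta\zeta$ in $H^0(\pH^1(K)_0)$ is the image of $\zeta''$ under the isomorphism $\eta:\pH^{-1}(K)\to\pH^1(K)$ of~\ref{bbd}. As $\eta\zeta=0$, we get $\zeta''=0$, contrary to $\zeta\neq0$. This proves~(\ref{goal}).
\end{proof}

\section{Comparison with Zhang}\label{comparison}
The closest earlier result is the following one, obtained by computer.

\begin{known}\cite[Theorem 1.1]{Zh}
There is a nonzero primitive element of degree $14$ in $\mathcal E_6$ which has trivial $\Sg_6$-degree and is fixed by $\Sg_5$.
\end{known}

The degree $14$ and the disproof of quadraticity are thus due to Zhang. Our argument needs a relation which is minimal for the Nichols algebra and fixed by all of $\Sg_6$. Proposition~\ref{seed} provides one without machine computation, although it gives no formula for it. Iterated brackets with $\omega$ then give the minimal relations of degrees $16,18,20,\dots$ in Theorem~\ref{coxeter}.

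For $\Sg_6$ itself, the constant $6-h$ in~(\ref{sltwo}) is zero and Proposition~\ref{raising} does not apply. So $\NA_{\Sg_n}$ is quadratic for $n\leq5$ and is not finitely presented for $n\geq7$, while the finite presentability of $\NA_{\Sg_6}$ remains open.

\end{document}
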